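\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[hmargin=1.02in,vmargin=0.91in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
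\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[3]
\title[BV estimates and inviscid limit near a strong shock]{Uniform BV Estimates and the Inviscid Limit near Strong Shocks for the One-Dimensional Navier--Stokes--Fourier Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the one-dimensional compressible Navier--Stokes--Fourier
equations near a viscous shock of arbitrary strength that satisfies
the Evans function condition. The perturbation is smooth at the
viscous scale and small in total variation, and it need not decay at
infinity. We prove that its total variation stays small for all time,
that the shock velocity has bounded variation, and that the solutions
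are stable in $L^1$, with constants independent of the size of the
dissipation. For large time the solution approaches the Riemann
pattern of its end states. As the dissipation vanishes, the whole
family of solutions converges to an entropy solution of the full Euler
system. The limit is global in time near one strong shock. It is local
in time for data of arbitrarily large total variation whose large
jumps are stable shocks. The proof uses spectral projections of the
linearized flux and interaction functionals built from localized
$L^2$ norms.
\end{abstract}
\maketitle

\section{Introduction}

In Lagrangian mass coordinates, the one-dimensional flow of a viscous
heat-conducting ideal gas obeys
\begin{equation}\label{eq:nsf}
 \begin{cases}
 v_t-u_x=0,\\
 u_t+p_x=\nu(\frac{\mu u_x}{v})_x,\\
 E_t+(pu)_x=\nu(\frac{\kappa\theta_x+\mu uu_x}{v})_x,
 \end{cases}
 \qquad x\in\R,\quad t>0.
\end{equation}
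The unknowns are the specific volume $v$, the velocity $u$ and the
temperature $\theta$, with $p=\frac{R\theta}{v}$ and
$E=c_v\theta+\frac{u^2}{2}$. The constants $R,c_v,\mu,\kappa>0$ are
fixed. The parameter $\nu>0$ measures the dissipation, and $\nu=0$
gives the Euler system. With $U=(v,u,E)$ we abbreviate \eqref{eq:nsf}
to $U_t+f(U)_x=\nu(B(U)U_x)_x$. A state is positive if $v,\theta>0$.
If $U$ solves \eqref{eq:nsf}, then $U(\nu t,\nu x)$ solves it with
$\nu=1$. We take $\nu=1$ whenever $\nu$ is not displayed.

Let two positive states $U_-$ and $U_+$ be joined by an Euler $3$-shock
of speed $\sigma$. Thus $0<c_+<\sigma<c_-$, where $c_\pm$ are the
Lagrangian sound speeds. Let $U^E$ equal $U_\pm$ on $\pm x>0$.
Whatever the strength of the shock, \eqref{eq:nsf} has a traveling wave
$U^S(x-\sigma t)$ with $U^S(\pm\infty)=U_\pm$~\cite{Gil}. We call it
\emph{stable} if the Evans function of the linearized operator has no
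zero in $\operatorname{Re}\lambda\ge0$ other than a simple zero at the
origin. This is the spectral condition of~\cite{MZ03,MZ04}. It holds
for all weak shocks~\cite{HZ,MZweak}, and it has been checked
numerically up to infinite Mach number for a wide range of
gases~\cite{HLZ}.

For $h=(h_1,h_2,h_3)$ write $\hat h=(h_2,h_3)$. We measure
perturbations by
\[
 \|h\|_{\cA^j}=\int_\R\|h\|_{H^j(x,x+1)}\dd x,\qquad
 \cN(Z)=\|Z\|_{L^\infty}+\|Z_x\|_{\cA^6}+\|\hat Z_{xx}\|_{\cA^6}.
\]
We have $W^{j+1,1}\subset\cA^j\subset W^{j,1}$. Hence $\cN(Z)$ controls
the total variation $\TV(Z)$. Conversely, fix a mollifier $\rho\in C_c^\infty(\R)$
and put $\rho_\nu=\nu^{-1}\rho(\cdot/\nu)$. Then
$\cN(\rho*Z)\le C(\|Z\|_{L^\infty}+\TV(Z))$.

Kang, Vasseur and Wang~\cite{KVW} proved that a superposition of a weak
rarefaction, a weak contact wave and a weak shifted shock is
asymptotically stable under small $H^1$ perturbations. For $H^2$
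perturbations, Chen~\cite{Chen} obtained decay rates toward this
pattern, building on the single-shock result of Chen and Wang~\cite{CW}.
Mascia and Zumbrun~\cite{MZ04} showed that a stable shock of any
strength is orbitally stable under small smooth integrable
perturbations. Small $BV\cap L^1$ perturbations of a constant state are
treated in~\cite{WYZ}. In the variables of \eqref{eq:nsf}, all these
perturbations tend to zero with $\nu$. The total variation does not
change under the scaling. A bound on it for all time is therefore also a
bound uniform in $\nu$, and it covers flows with infinitely many
interacting waves.

For the Euler system, solutions of small total variation were
constructed by Glimm~\cite{Glimm}, and solutions containing strong
shocks in~\cite{Chern,Sch,LT}. Bianchini and Bressan~\cite{BB} proved
uniform $BV$ and $L^1$ estimates for the artificial viscosity $B=I$ and
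small data. Haspot and Jana~\cite{HJ} obtained $BV$ bounds for small
data and invertible viscosity matrices that commute with $df$. The case
of physical viscosity is posed as an open problem in~\cite{Bsurvey}.
The relative entropy method gives the inviscid limit to small $BV$
solutions of the barotropic system with a density-dependent
viscosity~\cite{CKV}, and to entropy waves of the full
system~\cite{FLV}. Matched asymptotic expansions give the limit to
piecewise smooth solutions with weak shocks~\cite{GX} or with stable
strong shocks~\cite{Rou,GMWZ}. We know of no uniform $BV$ estimate near
a strong shock in the literature on general systems, even for $B=I$.

We prove such an estimate for \eqref{eq:nsf}. There are three steps.
\begin{enumerate}
\item The equations say that $U_t=-\cF U_x$, where $\cF$ is the
      linearized flux, including its viscous part. Near a constant
      state we replace $\cF$ by a bounded operator $\sS$ on functions of
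      $(t,x)$ that is close to $df$. Up to an initial layer, $\sS$ agrees
      with $\cF$ on solutions of the linearized equations. Its spectral
      projections split these solutions into three families. The
      coupling terms are antisymmetric, and they vanish on the
      derivative of a traveling wave. This replaces the center
      manifold decomposition of~\cite{BB}.
\item No maximum principle is available for the three families. We show
      instead that an exponentially localized $L^2$ norm of each one
      satisfies a transport inequality. Transversal interactions are
      then bounded by Glimm's potential. Interactions within a family
      are bounded by a Hilbert space version of the area functional
      of~\cite{BB}.
\item We apply these estimates on both sides of the strong shock. Only a
      small fraction of the waves leaving the shock ever returns to it.
      The shock layer can therefore be compared with the linearization
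      at $U^S$, to which~\cite{MZ03} applies. As in~\cite{CW}, we estimate
      the time derivative in the shifted frame and then recover the
      spatial derivatives.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $U^S$ be a stable viscous $3$-shock of any strength. There exist
$\delta_0,c_1,C>0$ with the following property. Let $U_0$ be smooth,
with integrable derivatives of all positive orders, and let
$\delta=\cN(U_0-U^S)\le\delta_0$. Then the solution of \eqref{eq:nsf}
with $\nu=1$ and datum $U_0$ is global. There is a smooth shift $X(t)$
with $X(0)=0$ such that $Z(t,\xi)=U(t,\xi+\sigma t+X(t))-U^S(\xi)$
satisfies
\begin{equation}\label{eq:main}
 \sup_{t\ge0}\big(\cN(Z(t))+|\dot X(t)|\big)+\int_0^\infty|\ddot X|\dd t
 +\sup_{\xi\in\R}\int_0^\infty|Z_t(t,\xi)|\dd t\le C\delta .
\end{equation}
Any two such solutions satisfy
\begin{equation}\label{eq:lip}
 \sup_{t\ge0}\|U(t)-\widetilde U(t)\|_{\cA^6}
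 \le C\|U_0-\widetilde U_0\|_{\cA^6}.
\end{equation}
Let $U^r(\frac xt)$ be the Euler Riemann solution with data
$U_0(\pm\infty)$, and let $\sigma_\infty$ be the speed of its $3$-shock.
As $t\to\infty$, we have $U(t,t\,\cdot)\to U^r$ in $L^1_{\rm loc}$ and
$\sigma+\dot X(t)\to\sigma_\infty$. Moreover, for a viscous profile
$U^S_\infty$ of that shock,
\begin{equation}\label{eq:sector}
 \lim_{t\to\infty}\ \sup_{|\xi|\le c_1t}
 |U(t,\xi+\sigma t+X(t))-U^S_\infty(\xi)|=0.
\end{equation}
\end{theorem}

The end states of $U_0$ are free to vary near $U_\pm$. In general $U^r$
thus consists of a weak $1$-rarefaction or $1$-shock, a weak contact
discontinuity, and the strong $3$-shock. In the next two theorems, an
entropy solution is a weak solution of the Euler system with
$(R\log v+c_v\log\theta)_t\ge0$.

\begin{theorem}\label{thm:limit}
Let $U^S$ be as in Theorem~\ref{thm:main}. There exist $\delta_1,C>0$
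such that the following holds for $U_0=U^E+Z_0$ with
$\|Z_0\|_{L^\infty}+\TV(Z_0)\le\delta_1$. For every $\nu>0$, the solution
$U^\nu$ of \eqref{eq:nsf} with datum
\begin{equation}\label{eq:prepared}
 U^\nu(0,x)=U^S(\tfrac x\nu)+(\rho_\nu*Z_0)(x)
\end{equation}
is global. For all $t\ge0$ and any two such data,
\begin{equation}\label{eq:uniform}
 \TV(U^\nu(t))\le C,\qquad
 \|U^\nu(t)-\widetilde U^\nu(t)\|_{L^1}\le C\|U_0-\widetilde U_0\|_{L^1}.
\end{equation}
As $\nu\to0$, the whole family $U^\nu$ converges in
$C([0,T];L^1_{\rm loc})$, for every $T$, to an entropy solution with
datum $U_0$.
\end{theorem}

\begin{theorem}\label{thm:large}
For each compact set $\Omega$ of positive states there is
$\delta_\Omega>0$ with the following property. Let $U_0:\R\to\Omega$
have finite total variation, of any size. Suppose that its jumps of size
at least $\delta_\Omega$, located at $x_1,\dots,x_J$, are $1$-shocks or
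$3$-shocks $U^E_j$ with stable profiles $U^S_j$. Prescribe
\[
 U^\nu(0,\cdot)=\sum_{j}U_j^S\Big(\frac{\cdot-x_j}{\nu}\Big)
 +\rho_\nu*\Big(U_0-\sum_jU^E_j(\cdot-x_j)\Big).
\]
Then there are $T,\nu_0,C>0$ such that, for $\nu\le\nu_0$, the solution
of \eqref{eq:nsf} exists on $[0,T]$ and $\TV(U^\nu(t))\le C$. As
$\nu\to0$, it converges in $C([0,T];L^1_{\rm loc})$ to an entropy
solution with datum $U_0$.
\end{theorem}

\begin{remark}
We do not prove the Evans condition for strong shocks. An eigenvalue
with positive real part would contradict \eqref{eq:lip}, so the
conclusion does require spectral information. In the two global theorems the
waves other than the $3$-shock are weak. No rate is asserted in
\eqref{eq:sector}, since no rate is assumed for $U_0$ at infinity.
\end{remark}

Section~\ref{sec:prelim} introduces the localized norms and the basic
linear estimates. Section~\ref{sec:outer} proves the $L^1$ estimate near
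a constant state, and Section~\ref{sec:comparison} carries it across the
shock. The three theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We use two small parameters. First $\eps$ is fixed, and we put
\[
 \beta=\eps^2,\qquad \alpha=\eps^3.
\]
The size $\eta$ of the perturbation is then taken small in terms of
$\eps$. Constants $C_0,c_0>0$ are independent of $\eps$, while $C,c>0$
may depend on it. None of them depends on $\eta$ or on the final time
$T$. The symbol $\iint$ means integration over $[0,T]\times\R$.

\subsection{Localized norms}

A function on $[0,T]\times\R$ is \emph{regular} if it is smooth and
belongs, with all its derivatives, to $C([0,T];L^1)$. Let $\cY$ be the
space of regular $\R^3$-valued functions that vanish for $t\le1$. Fix a
smooth $\chi_0(t)$ equal to $0$ for $t\le1$ and to $1$ for $t\ge2$.

To a point $(t,x)$ we attach the weight
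$K(\tau,y)=e^{-\beta(t-\tau)-\alpha|y-x|}$, $0\le\tau\le t$, and the norms
\begin{gather*}
 |h(\tau)|_{j,x}^2=\sum_{l\le j}\int_\R e^{-2\alpha|y-x|}
       |\partial_y^lh(\tau,y)|^2\dd y,\\
 \|h\|_j^2=\int_0^te^{-2\beta(t-\tau)}|h(\tau)|_{j,x}^2\dd\tau,\qquad
 [h]_j=\sup_{\tau\le t}e^{-\beta(t-\tau)}|h(\tau)|_{j,x}.
\end{gather*}
Thus $\|h\|_j$ and $[h]_j$ are \emph{functions of} $(t,x)$. We write
$\|h\|=\|h\|_0$, denote its inner product by $\langle\cdot,\cdot\rangle$,
and set
\[
 |g\wedge h|=\big(\|g\|^2\|h\|^2-\langle g,h\rangle^2\big)^{\frac12}
 =\|g\|\min_{z\in\R}\|h-zg\|.
\]
A superscript $(r)$ on a norm means that $K$ is replaced by $K^r$, and a
prime stands for $r=\frac12$. For a function of time we put
$[a](t)=\sup_{\tau\le t}e^{-\beta(t-\tau)/2}|a(\tau)|$, so that
$\|ah\|_j\le[a]\,\|h\|_j'$. The global norms are
\[
 \cX_j(h)=\iint\|h\|_j,\qquad
 \cX_j^+(h)=\iint e^{\alpha|x|/2}\|h\|_j,\qquad
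 \cT_j(h)=\int_0^T\|h\|_j(t,0)\dd t.
\]

The integral $\int|h|_{j,x}\dd x$ is equivalent to $\|h\|_{\cA^j}$.
From the form of $K$,
\begin{equation}\label{eq:slow}
 \big|\partial_x\|h\|_j\big|\le\alpha\|h\|_j,\qquad
 \partial_t\|h\|_j\ge-\beta\|h\|_j,\qquad
 \sup_x\|h\|_j\le\alpha\int_\R\|h\|_j\dd x .
\end{equation}
Divide $[0,t]\times\R$ into unit squares, starting from time $t$. The
$L^2H^j$ norm on one square is bounded by $C\|h\|^{(r')}_j$ at every
point on its upper side or within distance one above it. Hence, for
$r,r'\in\{\frac12,1,2\}$,
\begin{equation}\label{eq:weights}
 \|h\|_j^{(r)}(t,x)\le C\int_\R e^{-r\alpha|y-x|}
 \Big(\|h\|_j^{(r')}(t,y)+\int_0^te^{-r\beta(t-\tau)}
       \|h\|_j^{(r')}(\tau,y)\dd\tau\Big)\dd y .
\end{equation}
In particular $\iint\|h\|_j^{(r)}$ is equivalent to $\cX_j(h)$. The same
subdivision gives
\begin{align}
 &\int_0^T[a]\dd t\le C\int_0^T[h]_0(t,0)\dd t
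   \qquad\text{if }|a(t)|\le|h(t)|_{0,0},\label{eq:scalar}\\
 &\int_\R\|h\|_j'\dd x\le C\sup_{\tau\le t}
   \big(\|h(\tau)\|_{\cA^j}+\|h_t(\tau)\|_{\cA^j}\big).\label{eq:timereg}
\end{align}

\subsection{The linearized equations}

Let $V(t,x)$ be a smooth function with positive values, and let $s(t)$
be the speed of the frame. We do not require $V$ to be a solution. Define
\begin{gather*}
 \cF h=(df(V)-s)h-B(V)h_x-(dB(V)h)V_x,\qquad
 \cL=\partial_t+\partial_x\cF,\\
 G=V_t+\big(f(V)-sV-B(V)V_x\big)_x=V_t+\cF V_x .
\end{gather*}
Then $\cL V_x=G_x$ and $\cL V_t=G_t+\dot sV_x$. The first component of
$f$ is linear, and the first row and column of $B$ vanish. With
$\partial_t^s=\partial_t-s\partial_x$, the equation $\cL h=F$ therefore reads
\begin{equation}\label{eq:block}
 \partial_t^sh_1-h_{2,x}=F_1,\qquad
 \partial_t^s\hat h-(b\,\hat h_x+\mathsf ch)_x=\hat F,\qquad
 b=\frac1v\begin{pmatrix}\mu&0\\(\mu-\frac\kappa{c_v})u&\frac\kappa{c_v}\end{pmatrix}.
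\end{equation}
Here $v,u$ are components of $V$, and $\mathsf c$ is a smooth function of
$(V,\hat V_x)$. We write $H^j_{\rm ul}$ for the uniformly local Sobolev
space.

\begin{lemma}\label{lem:energy}
Suppose that $V$ stays in a compact set of positive states, that $s$ is
bounded, that $V_x,V_t$ are bounded in $H^6_{\rm ul}$, and that
$\sup|G_1|$ is sufficiently small. Let $h$ be smooth and bounded with
all its derivatives. For $1\le j\le6$,
\begin{align}
 &|h(t)|_{j,x}^2\le Ce^{Ct}\Big(|h(0)|_{j,x}^2
        +\int_0^t|\cL h|_{j,x}^2\dd\tau\Big),\label{eq:gronwall}\\
 &\|h\|_j+[h]_j\le C\big(\|h\|+\|\cL h\|_j
        +e^{-\beta t}|h(0)|_{j,x}\big).\label{eq:damping}
\end{align}
The same estimates hold with $\alpha,\beta$ halved.
\end{lemma}

\begin{proof}
We omit the index $x$. The matrix $b$ is triangular with positive
diagonal, so $\operatorname{diag}(M_0,1)\,b$ is uniformly positive for a
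large constant $M_0$. Give $h_2$ the weight $M_0$ in the norms.
Differentiate \eqref{eq:block} up to $j$ times and test with
$e^{-2\alpha|y-x|}$ times the same derivative of $h$. Integrating the
second equation by parts gives
\begin{equation}\label{eq:basic}
 \frac{\mathrm d}{\mathrm dt}|h|_j^2+c_0|\hat h_x|_j^2
 \le C_0\big(|h|_j^2+|F|_j^2\big).
\end{equation}
Only the bounds of $b$ and $\mathsf c$ in $H^6_{\rm ul}$ are used here.
This proves \eqref{eq:gronwall}.

For \eqref{eq:damping} we use the linearized effective velocity
$w=\frac\mu vh_{1,x}-h_2$ of Kanel'~\cite{Kanel}. We have
$\partial_t^sv=u_x+G_1$ and
\[
 \partial_t^sh_2=\frac\mu vh_{2,xx}
   +\frac1v\Big(p-\frac{\mu u_x}{v}\Big)h_{1,x}+F_2+\cdots,
\]
where the dots are linear in $h$ and $\hat h_x$. Consequently
\[
 \partial_t^sw+\Big(\frac p\mu+\frac{G_1}v\Big)w
 =\frac\mu vF_{1,x}-F_2+\cdots,
\]
with dots of the same type and coefficients bounded in $H^5_{\rm ul}$.
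For small $\alpha$ it follows that
\[
 \frac{\mathrm d}{\mathrm dt}|\partial^{j-1}w|_0^2+c_0|\partial^{j-1}w|_0^2
 \le C_0\big(|h|_{j-1}^2+|\hat h|_j^2+|F|_j^2\big).
\]
Add a large multiple of this inequality to \eqref{eq:basic}. Then use
\[
 |h|_j^2\le C_0\big(|\partial^{j-1}w|_0^2+|h|_{j-1}^2+|\hat h|_j^2\big),\qquad
 |h|_{j-1}^2+|\hat h|_j^2\le\iota\big(|h|_j^2+|\hat h_x|_j^2\big)+C_\iota|h|_0^2
\]
with $\iota$ small. We obtain an energy $\mathcal E$, equivalent to
$|h|_j^2$, with $\mathcal E'+c_0\mathcal E\le C_0(|h|_0^2+|F|_j^2)$.
Multiplication by $e^{2\beta t}$ and integration give \eqref{eq:damping}.
\end{proof}

The difference of two solutions $U,\widetilde U$ of \eqref{eq:nsf}
satisfies \eqref{eq:block} with $V=U$, $s=0$, $F=0$, and $\mathsf c$ a smooth
function of $(U,\widetilde U,\widetilde U_x)$. Suppose that these three
functions are bounded in $H^6_{\rm ul}$, that the states stay in a
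compact positive set, and that the data agree on $[x-L,x+L]$. Then
\eqref{eq:basic} gives
\begin{equation}\label{eq:speed}
 |U(t)-\widetilde U(t)|_{6,x}\le Ce^{Ct-\alpha L}.
\end{equation}
This is a variant of the comparison estimate in~\cite[Lemma~4.1]{Chen}.

We use the standard local theory for \eqref{eq:nsf}; see for
example~\cite[Section~3]{KVW}. Data as in Theorem~\ref{thm:main} give a
unique smooth solution, which depends smoothly on parameters. It can be
continued while it stays in a compact positive set and $U_x$ stays
bounded in $H^2$. By \eqref{eq:gronwall}, which then holds for all $j$,
the functions $U_x$ and $U_t$ are regular.

\subsection{The viscous shock wave}

The profile and its derivatives converge at a rate $e^{-a_0|x|}$, and we
assume $2\alpha\le a_0$. Let $\cL^S$ be the operator $\cL$ for $V=U^S$
and $s=\sigma$. Note that $\cL^SU^S_x=0$. For a stable shock, Mascia and
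Zumbrun~\cite{MZ03} proved pointwise bounds on the Green function of
$\cL^S$; see also~\cite{MZ04}. We use the following part of their result.
The Green function is a sum
\[
 \mathcal H(x,t;y)+U^S_x(x)\,\mathsf e(y,t)+\widetilde{\mathcal G}(x,t;y),
\]
where $\mathcal H$ is a matrix of size $O(e^{-ct})$ times the Dirac mass
at $y=x+\sigma t$, the row vector $\mathsf e$ is bounded, and
\begin{equation}\label{eq:green}
 |\widetilde{\mathcal G}(x,t;y)|\le Ce^{-c(|x-y|+t)}
 +Ct^{-\frac12}\sum_k\exp\Big(-\frac{(x-b_k'y-a_k't)^2}{Ct}\Big).
\end{equation}
The sum is finite, the $b_k'$ are constants, and each $a_k'$ is an
eigenvalue of $df(U_\pm)-\sigma$. By the Lax condition, $a_k'\ne0$.

Fix $\ell\in C_c^\infty(\R;\R^3)$ with $\int\ell\cdot U^S_x\dd x=1$. Write
$\ell(h)=\int\ell\cdot h\dd x$ and $\mathsf Ph=h-\ell(h)U^S_x$.

\begin{lemma}\label{lem:shock}
If $U^S$ is stable and $h\in\cY$, then
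$\cT_0(\mathsf Ph)\le C\cX_0^+(\cL^Sh)$.
\end{lemma}

\begin{proof}
Put $F=\cL^Sh$ and use Duhamel's formula. The projection $\mathsf P$
removes the term with $\mathsf e$, and it is bounded for $\cT_0$. The term
with $\mathcal H$ is at most
$C\int_0^te^{-c\tau}|F(t-\tau,x+\sigma\tau)|\dd\tau$. By Minkowski's
inequality and \eqref{eq:slow}, its $\cT_0$ norm is at most $C\cX_0(F)$.
In \eqref{eq:green} use $e^{-z^2/(Ct)}\le e^{-r|z|+Cr^2t/4}$ with a small
$r>0$. Since $a_k'\ne0$,
\[
 |\widetilde{\mathcal G}(x,t;y)|\le k(t)\,e^{\alpha(|x|+|y|)/2},\qquad
 k(t)=C(1+t^{-\frac12})e^{-ct}.
\]
At the point $(t,0)$, the norm $\|\cdot\|$ of the corresponding term is
thus at most $C\int_0^tk(\tau)\int e^{\alpha|y|/2}\|F\|(t-\tau,y)\dd y\dd\tau$.
Integration in $t$ completes the proof.
\end{proof}

\section{A priori estimates near a constant state}\label{sec:outer}

In this section $U_*$ is one of the states $U_\pm$. Put
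$A_0=df(U_*)-\sigma$ and $B_0=B(U_*)$. On $\R^3$ we use the inner product
with quadratic form
\[
 \frac{p_*}{v_*}h_1^2+h_2^2+\frac{(h_3-u_*h_2)^2}{c_v\theta_*}.
\]
Then $A_0$ and $B_0$ are symmetric and $h\cdot B_0h\ge c_0|\hat h|^2$. The
eigenvalues $\lambda_1<\lambda_2<\lambda_3$ of $A_0$ are nonzero. Let
$\pi_i$ be its eigenprojections. Since $(1,0,0)$ is not an eigenvector,
$\pi_iB_0\pi_i=b_i\pi_i$ with $b_i>0$.

We consider a pair $(V,s)$ on $[0,T]$ for which $P=V_x$ and $Q=-V_t$ are
regular, and
\begin{equation}\label{eq:H}
 \begin{gathered}
 |s-\sigma|+|\dot s|+\|V-U_*\|_{L^\infty}+\|P\|_{\cA^6}+\|Q\|_{\cA^6}
   +\|e^{\alpha|x|}G\|_{H^3}\le\eta\quad\text{for all }t,\\
 \int_0^T[\dot s]\dd t+\cX_2(\cL Q)\le\eta .
 \end{gathered}
\end{equation}
In the term with $G$, the weight is applied after differentiation. The
residual $G$ is localized in space, but it need not be integrable in time.

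\begin{proposition}\label{prop:outer}
For small $\eps$ and $\eta$ there are linear operators $\Pi_i$ with
$\Pi_1+\Pi_2+\Pi_3=1$ and the following property. For $h\in\cY$, the
functions $N_i=\|\Pi_ih\|$ satisfy
\begin{equation}\label{eq:transport}
 \partial_tN_i+\partial_x(\Lambda_iN_i)\le C\|\cL h\|_2+\Xi,\qquad
 |\Lambda_i-\lambda_i|\le C_0\sqrt\eps,\qquad
 \iint\Xi\le C\eta\,\cX_2(\cL h),
\end{equation}
with $\Xi\ge0$. If $(V,s)=(U_*,\sigma)$, then $\Xi=0$. In particular,
\begin{equation}\label{eq:outer}
 \sup_t\int_\R\|h\|\dd x+\sup_x\int_0^T\|h\|_2\dd t\le C\cX_2(\cL h).
\end{equation}
\end{proposition}

\subsection{Construction of the projections}

Write $\cF=A+\sD$ with $A=df(U_*)-s(t)$. The first component of $\sD h$
vanishes, and $|\sD h+B_0h_x|_{j,x}\le C_0\eta(|h|_{j,x}+|\hat h_x|_{j,x})$
for $j\le2$. Suppose that $(\cL+\eps)h=F+\widetilde F_x$ with
$\widetilde F_1=0$. Since $A$ is symmetric, the weighted energy identity
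gives
\[
 \frac12\frac{\mathrm d}{\mathrm dt}|h|_{j,x}^2+\eps|h|_{j,x}^2+c_0|\hat h_x|_{j,x}^2
 \le C_0(\alpha+\eta)|h|_{j,x}^2+|F|_{j,x}|h|_{j,x}+C_0|\widetilde F|_{j,x}^2 .
\]
As $\alpha,\beta,\eta\ll\eps$, we obtain, for $j\le2$,
\begin{equation}\label{eq:resolvent}
 \eps\|h\|_j^2+\|\hat h_x\|_j^2\le C_0\big(\eps^{-1}\|F\|_j^2
   +\|\widetilde F\|_j^2+e^{-2\beta t}|h(0)|_{j,x}^2\big).
\end{equation}
This estimate and the operator bounds below hold at every point $(t,x)$,
and for each of the weights $K^{1/2}$, $K$ and $K^2$.

Let $\sR$ be the inverse of $\cL+\eps$ with zero initial data. It is
causal, and it extends by density to the weighted spaces. Define
\[
 \sJ=\eps\sR,\qquad \sS=A+\sD\sJ .
\]
By \eqref{eq:resolvent}, $\|(\sS-A_0)h\|_j\le C_0\sqrt\eps\,\|h\|_j$.
Choose disjoint circles $\gamma_i$ around the $\lambda_i$, independent of
$\eps$ and not enclosing $0$. On them, $(\zeta-\sS)^{-1}$ is given by a
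Neumann series. The Riesz projections
\[
 \Pi_i=\frac1{2\pi\mathrm i}\oint_{\gamma_i}(\zeta-\sS)^{-1}\dd\zeta
\]
are real and causal, commute with $\sS$, and add up to the identity.
The operator $\sS^{-1}$ is bounded, and
\begin{equation}\label{eq:close}
 \|(\Pi_i-\pi_i)h\|_j\le C_0\sqrt\eps\,\|h\|_j,\qquad
 \|(\sS-\lambda_i)\Pi_ih\|\le C_0\sqrt\eps\,\|\Pi_ih\|.
\end{equation}

Set $\phi(h)=h_t+(\sS h)_x$. If $h(0)=0$, then $(1-\sJ)h=\sR\cL h$, and
therefore
\[
 \phi(h)=(1-\partial_x\sD\sR)\cL h=(\eps+\partial_t+A\partial_x)(1-\sJ)h .
\]
The energy estimate for the damped transport operator on the right gives
$\|(1-\sJ)h\|_1\le C\|\phi(h)\|_1$. Since $\cF-\sS=\sD(1-\sJ)$, we have
\begin{equation}\label{eq:phi}
 \|\phi(h)\|_1\le C\|\cL h\|_2,\qquad
 \|(\cF-\sS)h\|\le C\|\phi(h)\|_1 .
\end{equation}

We shall replace $P$ and $Q$ by $Q^\flat=\chi_0Q\in\cY$ and
$P^\flat=\sS^{-1}Q^\flat$. The errors are measured by
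\[
 \Upsilon=\|G\|_3'+[\dot s]+\|\cL Q\|_2'
   +e^{-\beta t/2}\big(|P(0)|_{2,x}'+|Q(0)|_{2,x}'\big).
\]
We have $\sS P-Q=G-\sD(1-\sJ)P$. The function $(1-\sJ)P$ has initial
value $P(0)$, and $(\cL+\eps)(1-\sJ)P=G_x$. Apply \eqref{eq:resolvent} to
it, and apply \eqref{eq:gronwall} to $Q$ for $t\le2$. This gives
\begin{equation}\label{eq:flat}
 \|\sS P-Q\|_1'+\|Q-Q^\flat\|'+\|P-P^\flat\|'\le C\Upsilon,\qquad
 \cX_2(\cL Q^\flat)\le C\eta .
\end{equation}

The derivative of $\cF h$ with respect to $V$ in the direction $g$ is
\[
 \cB(g,h)=d^2f(g,h)-(dB\,g)h_x-(dB\,h)g_x-d^2B(g,h)V_x .
\]
Its first component vanishes, and it does not contain $h_{1,x}$.
Differentiating the identity $(\cL+\eps)\sR=1$ gives, on $\cY$,
\begin{equation}\label{eq:comm}
 \begin{aligned}
 [\partial_x,\sS]h&=(1-\sD\sR\partial_x)\,\cB(P,\sJ h),\\
 [\partial_t,\sS]h&=-(1-\sD\sR\partial_x)\,\cB(Q,\sJ h)
        -\dot sh+\sD\sR(\dot s\,\partial_x\sJ h).
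 \end{aligned}
\end{equation}
By \eqref{eq:resolvent}, $\sD\sR\partial_x$ is bounded on functions with
zero first component. Thus $[\partial_x,\sS]$ is bounded for
$\|\cdot\|_0$ and $\|\cdot\|_1$, and $[\partial_t,\sS]$ is bounded from
$\|\cdot\|_2$ to $\|\cdot\|_1$. We may differentiate the Neumann series
term by term. For $\partial=\partial_t,\partial_x$ this yields
$[\partial,(\zeta-\sS)^{-1}]=(\zeta-\sS)^{-1}[\partial,\sS](\zeta-\sS)^{-1}$.
It also shows that, for $h\in\cY$, the functions $\Pi_ih$ and
$\Pi_i\sS^{-1}h$ lie in $L^2H^2$, with time derivatives in $L^2H^1$.

\begin{lemma}\label{lem:source}
Let $h\in\cY$, and let $\mathsf M$ be $\Pi_i$ or $\Pi_i\sS^{-1}$. Then
\begin{equation}\label{eq:source}
 \|\phi(\mathsf Mh)-\mathsf M\phi(h)\|_1^{(2)}
 \le C\big(|h\wedge P^\flat|+|h\wedge Q^\flat|+\Upsilon\|h\|+\eta\|\cL h\|_2\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\mathsf M$ commutes with $\sS$, the function on the left is
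$[\partial_t,\mathsf M]h+[\partial_x,\mathsf M]\sS h$. For
$\zeta\in\gamma_i$ put $\cC(g,h)=\cB(g,\sJ(\zeta-\sS)^{-1}h)$. By the
contour formula and \eqref{eq:comm}, the left side of \eqref{eq:source}
is at most
\[
 C\sup_{\zeta\in\gamma_i}\|\cC(P,\sS h)-\cC(Q,h)\|_1^{(2)}+C[\dot s]\,\|h\|_2 .
\]
The last term is acceptable by \eqref{eq:damping}. Products of $H^1$
functions lie in $H^1$, with the weights multiplied. Hence
\eqref{eq:resolvent} gives $\|\cC(g,h)\|_1^{(2)}\le C[g]_2\|h\|_1$. We write
\begin{equation}\label{eq:split}
 \begin{aligned}
 \cC(P,\sS h)-\cC(Q,h)&=\big(\cC(P,\sS h)-\cC(h,\sS P)\big)\\
 &\quad+\big(\cC(h,Q)-\cC(Q,h)\big)+\cC(h,\sS P-Q).
 \end{aligned}
\end{equation}
We have $\|\sS P-Q\|_1\le C\min\{\Upsilon,\eta\}$, so the last term is
acceptable by \eqref{eq:damping}.

Put $\mathfrak n(g)=\|g\|_2+[g]_2$ and
$\mathfrak s(g)=\|\cL g\|_2+e^{-\beta t}|g(0)|_{2,x}$. Then
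$\mathfrak n(g)\le C(\|g\|+\mathfrak s(g))$. Each of the other two terms
in \eqref{eq:split} is an antisymmetric bilinear function of $h$ and of
$g=P$ or $g=Q$. It does not change when $h$ is replaced by $h-zg$, so it
is bounded by $C\mathfrak n(g)\mathfrak n(h-zg)$ for every $z\in\R$. Here
$\mathfrak n(g)\le C\eta$ and $\mathfrak s(g)\le C\Upsilon$. If
$\|g\|\le\mathfrak s(g)$, then $\mathfrak n(g)\le C\Upsilon$ and we take
$z=0$. Otherwise $\mathfrak n(g)\le C\|g\|$, and we take
$z=\langle h,g\rangle/\|g\|^2$, so that $|z|\,\|g\|\le\|h\|$. In both cases
\[
 \mathfrak n(g)\,\mathfrak n(h-zg)
 \le C\big(|g\wedge h|+\Upsilon\|h\|+\eta\|\cL h\|_2\big).
\]
Finally, \eqref{eq:flat} lets us replace $P,Q$ by $P^\flat,Q^\flat$.
\end{proof}

\subsection{The estimate for one family}

An \emph{$i$-wave} is a function $\Pi_i(g+\sS^{-1}\tilde g)$ with
$g,\tilde g\in\cY$. We also consider pairs of $i$-waves, regarded as
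functions with values in the $3\times2$ matrices. Operators act on each
column, and inner products are summed over the columns. Define
\[
 \Theta=[P]_2'+[Q]_2'+[\dot s]\le C\eta,\qquad
 \lambda_*=\frac{\langle\sS P^\flat,P^\flat\rangle}{\|P^\flat\|^2},\qquad
 \Sigma(h)=\|\phi(h)\|_1+\Theta\,\|(\sS-\lambda_*)h\|,
\]
with $\lambda_*=0$ where $\|P^\flat\|=0$. Numbers such as $\lambda_*$
depend on the base point $(t,x)$. Inside a norm at that point they are
treated as constants. Thus $\Sigma$ is a seminorm at each point.

\begin{lemma}\label{lem:one}
Let $h$ be an $i$-wave or a pair of $i$-waves, and let $N=\|h\|$. Where
$N>0$, there are functions $\Lambda$ and $\cD\ge0$ such that
\begin{equation}\label{eq:one}
 N_t+(\Lambda N)_x+c\,\cD\le C\Sigma(h),\qquad
 |\Lambda-\lambda_i|\le C_0\sqrt\eps .
\end{equation}
Moreover, $N\le C(\cD+\Sigma(h))$ at every point where one of the
following holds:
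\begin{enumerate}
\item[(a)] $|N_x|>\frac\alpha4N$;
\item[(b)] $|N_t|>\frac\beta4N$;
\item[(c)] $h$ is a pair, and $\|hz\|\ge\frac14N$ for all unit vectors
           $z\in\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the base point, write $\phi=\phi(h)$, and set
\[
 \varsigma=\|\phi\|_1,\quad
 \lambda=\frac{\langle\sS h,h\rangle}{N^2},\quad
 k=\frac{\langle h_x,h\rangle}{N^2}=\frac{N_x}N,\quad
 m=\sS h-\lambda h,\quad n=h_x-kh .
\]
Both $m$ and $n$ are orthogonal to $h$. By \eqref{eq:slow} and
\eqref{eq:close}, $|k|\le\alpha$ and
$|\lambda-\lambda_i|+\|m\|/N\le C_0\sqrt\eps$. We have
$N_t=\langle h_t,h\rangle/N$ and $\lambda N=\langle\sS h,h\rangle/N$.
Differentiation gives the identity in
\begin{equation}\label{eq:kato}
 N_t+(\lambda N)_x=\frac{\langle\phi,h\rangle+\langle m,n\rangle}{N},
 \qquad |\lambda_x|\le\frac{2\alpha\|m\|}{N}.
\end{equation}
For the inequality, let the derivative fall on the weight, which gives
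$\lambda_xN^2=\int_0^t\!\int\partial_x(K^2)\,m\cdot h\dd y\dd\tau$.

\smallskip
\emph{Step 1: $m$ is close to $-b_in$.}
Let $\bar A$ and $\bar B$ be the values of $df(V)-s$ and $B(V)$ at the base
point. The function
\[
 o(\tau,y)=|V(\tau,y)-V(t,x)|+|s(\tau)-s(t)|+|P(\tau,y)|+|P_y(\tau,y)|
\]
is at most $C\min\{\eta,\Theta K^{-1/2}\}$, by the Sobolev inequality and
integration of $P$, $Q$ and $\dot s$. By \eqref{eq:comm} and
\eqref{eq:resolvent}, the seminorm
$\cR(g)=\|og\|+\|[\partial_x,\Pi_i]g\|$ therefore satisfies
\begin{equation}\label{eq:R}
 \cR(g)\le C\min\{\eta\|g\|,\ \Theta\|g\|'\}
\end{equation}
for every $g$. Let $\tilde\lambda$ be the eigenvalue of $\bar A-k\bar B$
near $\lambda_i$, with eigenprojection $\tilde\pi$. Then
\[
 |\tilde\lambda-\lambda_i+b_ik|\le C_0(\alpha^2+\eta),\qquad
 |\tilde\pi-\pi_i|\le C_0(\alpha+\eta).
\]
Put $\tilde m=(\sS-\tilde\lambda)h$. Substitute $h_x=kh+n$ in $\cF h$ and
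use \eqref{eq:phi} to get
\[
 \|\tilde m-(\bar A-k\bar B-\tilde\lambda)h+\bar Bn\|
 \le C_0\eta\|n\|+C(\cR(h)+\varsigma).
\]
The matrix $\tilde\pi$ annihilates the middle term on the left. We also
have $\tilde m=\Pi_i\tilde m$ and $n=\Pi_in+[\partial_x,\Pi_i]h$. By
\eqref{eq:close} and $\pi_iB_0\pi_i=b_i\pi_i$,
\[
 \|\tilde m-\tilde\pi\tilde m\|\le C_0\sqrt\eps\,\|\tilde m\|,\qquad
 \|\tilde\pi\bar Bn-b_in\|\le C_0\sqrt\eps\,\|n\|+C_0\cR(h).
\]
Hence $\|\tilde m+b_in\|\le C_0\sqrt\eps(\|\tilde m\|+\|n\|)+C(\cR(h)+\varsigma)$.
The sum $\tilde m+b_in=(m+b_in)+(\lambda-\tilde\lambda)h$ is orthogonal.
In particular $\|\tilde m\|+\|n\|\le C_0(\|m\|+\|\tilde m+b_in\|)$. For small
$\eps$ we conclude that
\begin{equation}\label{eq:fick}
 \|m+b_in\|+|\lambda-\tilde\lambda|N\le\tfrac12\|m\|+C(\cR(h)+\varsigma).
\end{equation}
With \eqref{eq:R} and \eqref{eq:kato}, this gives
\begin{equation}\label{eq:rough}
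 \|n\|\le C(\|m\|+\eta N+\varsigma),\qquad
 N_t+(\lambda N)_x+\frac{\|m\|^2}{2b_iN}\le C\varsigma+C\cR(h)\frac{\|m\|}N .
\end{equation}

\smallskip
\emph{Step 2: a correction of the speed.}
Set
\[
 \tilde k=\frac{\lambda_i-\lambda}{b_i},\qquad
 d=\Big(|\tilde k|-\frac\alpha8\Big)_+,\qquad
 \psi=d^2\sgn\tilde k,\qquad \cD=\frac{\|m\|^2}N+d^2N .
\]
By \eqref{eq:fick} and the expansion of $\tilde\lambda$,
\begin{equation}\label{eq:kk}
 |\tilde k-k|N\le\frac\alpha{16}N+C(\|m\|+\varsigma).
\end{equation}
Using $N_x=kN$, $d\le1$ and the bound on $\lambda_x$, we find
\[
 (\psi N)_x\ge d^2\big(|\tilde k|-|\tilde k-k|\big)N-Cd\|m\|
 \ge\frac\alpha{32}d^2N-C\Big(\frac{\|m\|^2}N+\varsigma\Big).
\]
Let $\Lambda=\lambda-c'\psi$, where $c'>0$ is small in terms of $\eps$.
Then \eqref{eq:rough} yields
\begin{equation}\label{eq:almost}
 N_t+(\Lambda N)_x+2c\,\cD\le C\varsigma+C\cR(h)\frac{\|m\|}N .
\end{equation}
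If $|k|>\frac\alpha4$, then \eqref{eq:kk} gives
$\frac\alpha{16}N\le dN+C(\|m\|+\varsigma)$. By Young's inequality,
$N\le C(\cD+\varsigma)$. This proves (a). It also proves \eqref{eq:one} at
these points, because the last term in \eqref{eq:almost} is at most
$C\eta N$.

\smallskip
\emph{Step 3: the points where $|k|\le\frac\alpha4$.}
Let $\sE(\tau,y)=e^{k(y-x-\lambda(\tau-t))}$. Since
$|k\lambda|\le\frac\beta4$, we have $K^{1/4}\le\sE\le K^{-1/4}$. The
definitions of $m$, $n$ and $\phi$ give
\[
 \partial_y(h/\sE)=n/\sE,\qquad
 \partial_\tau(h/\sE)=(\phi-\lambda n-m_y)/\sE .
\]
Put $\mathsf a(\tau)=\int\rho(y-x)(h/\sE)(\tau,y)\dd y$. After an
integration by parts in the term $m_y$,
\[
 \sE(\tau,x)|\mathsf a'(\tau)|\le C\big(|\phi|_{0,x}+|n|_{0,x}+|m|_{0,x}\big).
\]
The weight $K\sE$ decays at a rate at least $\frac{3\alpha}4$ in $|y-x|$
and at least $\frac{3\beta}4$ in $t-\tau$. We use Hardy's inequality
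$\int_0^Le^{-2rz}|w(z)-w(0)|^2\dd z\le r^{-2}\int_0^Le^{-2rz}|w'|^2\dd z$,
first in $y$ for $h/\sE$, and then in $\tau$ for $\mathsf a$. With the
constant $\mathsf a_0=\mathsf a(t)$ it gives
\begin{equation}\label{eq:poincare}
 \|h-\sE\mathsf a_0\|\le C(\|m\|+\|n\|+\varsigma).
\end{equation}
As $N>0$ forces $t>1$, we have
$\|\sE\mathsf a_0\|'\le C|\mathsf a_0|\le C\|\sE\mathsf a_0\|$. Apply the
second bound in \eqref{eq:R} to $\sE\mathsf a_0$ and the first to
$h-\sE\mathsf a_0$. Then
\[
 \cR(h)\le C\Theta N+C\eta(\|m\|+\|n\|+\varsigma).
\]
By \eqref{eq:fick} the term $\|n\|$ can be absorbed, so
$\cR(h)\le C(\Theta N+\eta\|m\|+\varsigma)$. Insert this in
\eqref{eq:almost}. Since $\lambda$ minimizes $\|(\sS-\lambda)h\|$, we have
$\Theta\|m\|\le\Sigma(h)$, and \eqref{eq:one} follows.

\smallskip
\emph{Step 4: cases (b) and (c).}
By (a) we may assume $|k|\le\frac\alpha4$. It suffices to show
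$N\le C(\|m\|+\varsigma)$. From \eqref{eq:kato} and \eqref{eq:rough},
\[
 |N_t|\le(C_0\alpha+C\eta)N+C(\|m\|+\varsigma)
 \le\tfrac\beta8N+C(\|m\|+\varsigma),
\]
which settles (b). In case (c), the matrix $\pi_i\mathsf a_0$ has rank at
most one. Choose a unit vector $z$ in its kernel. Then
$hz=(\Pi_i-\pi_i)hz+\pi_i(h-\sE\mathsf a_0)z$. By \eqref{eq:close},
\eqref{eq:poincare} and \eqref{eq:rough},
$\frac14N\le(C_0\sqrt\eps+C\eta)N+C(\|m\|+\varsigma)$.
\end{proof}

Since $K>0$, the set where $N=0$ is a strip $\{t\le t_*\}$. The speed
$\Lambda$ has the sign of $\lambda_i$ and stays away from zero. Integrate
\eqref{eq:one} over $\R$, and also over $(-\infty,x)$ if $\lambda_i>0$ or
over $(x,\infty)$ if $\lambda_i<0$. Together with \eqref{eq:slow}, this gives
\begin{equation}\label{eq:mass}
 \sup_{t,x}N+\sup_t\int_\R N\dd x+\sup_x\int_0^TN\dd t+\iint\cD
 \le C\iint\Sigma(h).
\end{equation}

\subsection{Interaction estimates}

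For a sum $h$ of waves, put
\[
 \cM(h)=\sum_{i=1}^3\iint\Sigma(\Pi_ih).
\]
This is finite, by regularity and Lemma~\ref{lem:source}.

\begin{lemma}\label{lem:interaction}
Let $g,h$ be sums of waves. Then $\iint|g\wedge h|\le C\cM(g)\cM(h)$.
Moreover, $\|h\|'\le C\|h\|+\varrho_h$, where $\varrho_h\ge0$ and
$\iint\varrho_h\le C\cM(h)$.
\end{lemma}

\begin{proof}
The wedge is a seminorm in each argument. We may thus assume that $g$ is
a $j$-wave and $h$ is an $i$-wave, with $j\ge i$.

Let $j>i$. The two speeds in \eqref{eq:one} are then uniformly separated.
The time derivative of Glimm's potential
$\int_{x<y}\|g\|(t,x)\|h\|(t,y)\dd x\dd y$ is at most
\[
 -c\int_\R\|g\|\,\|h\|\dd x
 +C\cM(h)\int_\R\Sigma(g)\dd x+C\cM(g)\int_\R\Sigma(h)\dd x .
\]
Integration in time proves the claim, because $|g\wedge h|\le\|g\|\,\|h\|$.

Let $j=i$, and let $\Gamma(t,x)$ be the $2\times2$ Gram matrix of $g,h$ at
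$(t,x)$. Define
\[
 \omega(t,x,y)^2=\tr\big(\Gamma(t,x)\adj\Gamma(t,y)\big).
\]
The form $\tr(\Gamma\adj\widetilde\Gamma)$ is symmetric in its two
arguments, and $\omega(t,x,x)=\sqrt2\,|g\wedge h|$. As long as $g,h$ are
linearly dependent on $[0,t]\times\R$, the function $\omega$ vanishes
identically. After that time it is positive everywhere. It is
integrable in $(x,y)$, since it is at most
$\|g\|(t,x)\|h\|(t,y)+\|h\|(t,x)\|g\|(t,y)$.

Freeze the second factor and put $M=(\adj\Gamma(t,y))^{1/2}$. Then $\omega$
is the norm at $(t,x)$ of the pair of $i$-waves $(g,h)M$. The two rows of
$M$ have lengths $\|h\|(t,y)$ and $\|g\|(t,y)$. Hence
\[
 \Sigma((g,h)M)(t,x)\le\Sigma(g)(t,x)\,\|h\|(t,y)
       +\Sigma(h)(t,x)\,\|g\|(t,y)=:\Sigma^\sharp(t,x,y).
\]
Apply Lemma~\ref{lem:one} to this pair, and again with $x$ and $y$
exchanged. We mark the second application by a tilde. The two time
derivatives add up to $\omega_t$, so
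\[
 \omega_t+(\Lambda\omega)_x+(\widetilde\Lambda\omega)_y+c\,\cD
 \le C\big(\Sigma^\sharp+\widetilde\Sigma^\sharp\big).
\]
If $|x-y|\le1$, then
$e^{-2\alpha}\Gamma(t,y)\le\Gamma(t,x)\le e^{2\alpha}\Gamma(t,y)$. Also
$M\Gamma(t,y)M$ is a multiple of the identity. Thus condition (c) holds, and
\[
 |g\wedge h|(t,y)\le\omega\le C(\cD+\Sigma^\sharp)\qquad\text{for }|x-y|\le1.
\]
Integrate over $[0,T]\times\R^2$. By \eqref{eq:mass}, the integral of
$\Sigma^\sharp$ is at most $C\cM(g)\cM(h)$. This proves the first
assertion.

For the second, let $h$ be an $i$-wave and $N=\|h\|$. By \eqref{eq:slow}
and cases (a) and (b),
\[
 \mathsf b:=\big(|N_x|-\tfrac\alpha4N\big)_++\big(-N_t-\tfrac\beta4N\big)_+
 \le C(\cD+\Sigma(h)).
\]
Integration by parts gives
\begin{align*}
 \int_\R e^{-\alpha|y-x|/2}N(\tau,y)\dd y
   &\le CN(\tau,x)+C\int_\R e^{-\alpha|y-x|/2}\mathsf b(\tau,y)\dd y,\\
 \int_0^te^{-\beta(t-\tau)/2}N(\tau,x)\dd\tau
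   &\le CN(t,x)+C\int_0^te^{-\beta(t-\tau)/2}\mathsf b(\tau,x)\dd\tau .
\end{align*}
Insert these bounds in \eqref{eq:weights} with $r=\frac12$ and $r'=1$. The
terms containing $\mathsf b$ form $\varrho_h$. Their integral is at most
$C\iint\mathsf b\le C\cM(h)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Let $h\in\cY$. We first estimate the second term of $\Sigma$. By
\eqref{eq:damping} with the weight $K^{1/2}$, by \eqref{eq:flat} and by
Lemma~\ref{lem:interaction},
\[
 \Theta\le C\big(\|P^\flat\|'+\Upsilon\big)
 \le C\big(\|P^\flat\|+\varrho_{P^\flat}+\Upsilon\big).
\]
At a given point write $h=zP^\flat+h^\perp$ with $h^\perp$ orthogonal to
$P^\flat$. Since $\sS P^\flat=Q^\flat$ and
$\|P^\flat\|\,\|h^\perp\|=|h\wedge P^\flat|$,
\[
 \|P^\flat\|\,\|(\sS-\lambda_*)h\|
 \le|zP^\flat\wedge Q^\flat|+C|h\wedge P^\flat|
 \le|h\wedge Q^\flat|+C|h\wedge P^\flat| .
\]
Let $\mathsf M$ be as in Lemma~\ref{lem:source}. It is bounded and commutes
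with $\sS-\lambda_*$. Combine the last two displays with \eqref{eq:phi},
\eqref{eq:source} and \eqref{eq:weights}. We obtain
$\Sigma(\mathsf Mh)\le C\|\cL h\|_2+\Xi$, where
\[
 \iint\Xi\le C\iint\Big(|h\wedge P^\flat|+|h\wedge Q^\flat|
      +(\Upsilon+\varrho_{P^\flat})\|h\|\Big)+C\eta\,\cX_2(\cL h).
\]
Next, $\iint\Upsilon\|h\|\le C\eta\cM(h)$ by \eqref{eq:H} and
\eqref{eq:mass}. Indeed, we pair $\|G\|_3'\le C\eta e^{-\alpha|x|/2}$ with
$\sup_x\int\|h\|\dd t$, we pair $[\dot s]$ with $\sup_t\int\|h\|\dd x$, and we
pair the other terms with $\sup\|h\|$. Put
$\cM_*=\cM(P^\flat)+\cM(Q^\flat)$. Lemma~\ref{lem:interaction} now gives
\begin{equation}\label{eq:closing}
 \begin{gathered}
 \iint\Xi\le C(\eta+\cM_*)\cM(h)+C\eta\,\cX_2(\cL h),\\
 \cM(h)+\cM(\sS^{-1}h)\le C\cX_2(\cL h)+C(\eta+\cM_*)\cM(h).
 \end{gathered}
\end{equation}
For $h=Q^\flat$ we get $\cM_*\le C\eta+C(\eta+\cM_*)\cM_*$. By causality,
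this also holds with any $T'\le T$ in place of $T$. As a function of $T'$,
the quantity $\cM_*$ is continuous and vanishes for $T'\le1$. Therefore
$\cM_*\le C\eta$. For general $h$, \eqref{eq:closing} then gives
$\cM(h)\le C\cX_2(\cL h)$ and the bound on $\Xi$. So \eqref{eq:one} implies
\eqref{eq:transport}, and \eqref{eq:outer} follows from \eqref{eq:mass},
\eqref{eq:damping} and \eqref{eq:slow}. For $(V,s)=(U_*,\sigma)$, both
$\Theta$ and the commutators vanish.
\end{proof}

\section{Comparison estimates}\label{sec:comparison}

\subsection{Comparison with a constant state}

Let $(V,s)$ satisfy \eqref{eq:H}. We denote by $\cL_0$, $\sS^0$ and
$\Pi_i^0$ the operators for the pair $(U_*,\sigma)$. Inverses are taken with
zero initial data.

\begin{lemma}\label{lem:compare}
For $F\in\cY$ we have
$\cT_2(\cL^{-1}F-\cL_0^{-1}F)\le C\sqrt\eta\,\cX_4^+(F)$.
\end{lemma}

\begin{proof}
Assume $\cX_4^+(F)=1$. Put $h=\cL^{-1}F$, $h^0=\cL_0^{-1}F$ and $w=h-h^0$. By
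\eqref{eq:outer} and \eqref{eq:damping}, $\sup_x\int\|h\|_4\dd t\le C$. Since
$\cL_0w=(\cL_0-\cL)h$,
\begin{equation}\label{eq:wsource}
 \sup_x\int_0^T\|\cL_0w\|_2\dd t\le C\eta .
\end{equation}
The resolvent identity and \eqref{eq:resolvent} give
$\|(\sS-\sS^0)g\|\le C\eta\|g\|_1$. Hence also
$\|(\Pi_i-\Pi_i^0)g\|\le C\eta\|g\|_1$.

Suppose $\lambda_i>0$; the other case is symmetric. Take $L=\eta^{-1/2}$ and
integrate \eqref{eq:transport} over $x<-L$, both for $h$ and for $h^0$. This
gives
\[
 \int_0^T\big(\|\Pi_ih\|+\|\Pi_i^0h^0\|\big)(t,-L)\dd t
 \le C(e^{-\alpha L/2}+\eta)\le C\eta .
\]
Consequently $\int\|\Pi_i^0w\|(t,-L)\dd t\le C\eta$. Now apply
\eqref{eq:transport} to $w$ with the constant background, and integrate over
$-L<x<0$. By \eqref{eq:wsource},
$\cT_0(\Pi_i^0w)\le C\eta(1+L)\le C\sqrt\eta$. Sum over $i$ and use
\eqref{eq:damping} for $\cL_0$.
\end{proof}

\subsection{Construction of the shift}

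Let $U$ be a local solution with data as in Theorem~\ref{thm:main}. Define
$X$ by $X(0)=0$ and by the condition
\[
 \ell\big(U(t,\cdot+\sigma t+X(t))\big)=\ell(U_0).
\]
From now on $U$ is written in the shifted frame, whose space variable is
again called $x$. Thus $s=\sigma+\dot X$ and $U=U^S+Z$. By the implicit
function theorem, $X$ exists and is smooth as long as $\ell(U_x)\ne0$. Let
$\cL$ be the operator for the pair $(U,s)$. Its residual is zero, so
\begin{equation}\label{eq:Zt}
 \cL U_x=0,\qquad \cL Z_t=\dot sU_x,\qquad \ell(Z_t)=0 .
\end{equation}
We work on an interval $[0,T]$ on which
\begin{equation}\label{eq:boot}
 \sup_{t\le T}\big(|\dot X|+\cN(Z)+\|Z_t\|_{\cA^6}\big)+\cT_6(Z_t)\le\eta .
\end{equation}
Then $\ell(U_x)\ge\frac12$, and \eqref{eq:timereg} gives
\begin{equation}\label{eq:Ux}
 \int_\R\|Z_x\|_2'\dd x\le C\eta,\qquad \int_\R\|U_x\|_2'\dd x\le C.
\end{equation}

Choose smooth cutoffs $\chi_\pm(x)$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$
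on $\pm x\ge1$. Let $V^\pm=U_\pm+\chi_\pm Z$. Denote by $\cL^\pm$ the operator
for $(V^\pm,s)$, and by $\cL_0^\pm$ the operator for $(U_\pm,\sigma)$. Put
$\cK^\pm=\cL^\pm\chi_\pm-\chi_\pm\cL$. This is a second-order operator in $x$
that vanishes on $\pm x\le-1$. On $\pm x\ge1$ we have $U-V^\pm=U^S-U_\pm$.
Hence the coefficients of $\cK^\pm$ and their first four derivatives are
$O(e^{-a_0|x|})$. Since
$e^{-\alpha|y-x|-a_0|y|}\le e^{-\alpha|x|-\alpha|y|}$, it follows that
\begin{equation}\label{eq:K}
 \cX_j^+(\cK^\pm g)\le C\cT_{j+2}(g),\qquad j\le4 .
\end{equation}

\begin{lemma}\label{lem:sides}
Under \eqref{eq:boot}, both pairs $(V^\pm,s)$ satisfy \eqref{eq:H} with
$C\eta$ in place of $\eta$.
\end{lemma}

\begin{proof}
Apply $\ell$ to the second equation in \eqref{eq:Zt} and integrate by parts.
This gives $|\dot s|\le C|Z_t|_{0,0}\le C\eta$. By \eqref{eq:damping},
$[Z_t]_1(t,0)\le C\|Z_t\|(t,0)+C\eta e^{-\beta t}$. So \eqref{eq:scalar} gives
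$\int[\dot s]\dd t\le C\eta$. Next,
$\cL^\pm V^\pm_t=\chi_\pm\dot sU_x+\cK^\pm Z_t$. Its $\cX_2$ norm is at most
$C\eta$ by \eqref{eq:Ux} and \eqref{eq:K}.

With $\Phi(V)=f(V)-sV-B(V)V_x$, the residual of $V^\pm$ is
\[
 G^\pm=\Phi(U_\pm+\chi_\pm Z)_x-\chi_\pm\Phi(U^S+Z)_x .
\]
It vanishes when $Z=0$ and $s=\sigma$, and it vanishes on $\pm x\le-1$. On
$\pm x\ge1$ it also vanishes if $U^S$ is replaced by $U_\pm$. Thus $G^\pm$ and
its first three derivatives are $O(\eta e^{-a_0|x|})$. The remaining bounds
are immediate from \eqref{eq:boot}.
\end{proof}

\subsection{Comparison with the viscous shock}

\begin{proposition}\label{prop:linear}
Assume \eqref{eq:boot}. Let $h$ be a regular solution of $\cL h=0$, and put
$I_0=\|h(0)\|_{\cA^6}$. Write $\chi_0h=g+a(t)U_x$ with $\ell(g)=0$. Then
\begin{equation}\label{eq:linear}
 \sup_t\|h(t)\|_{\cA^6}+\int_0^T[\dot a]\dd t
 +\sup_x\int_0^T\big(\|g\|_6+[g]_6\big)\dd t
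 +\sum_\pm\cX_2\big(\cL^\pm(\chi_\pm g)\big)\le CI_0 .
\end{equation}
\end{proposition}

\begin{proof}
We have $g\in\cY$ and $\cL g=F-\dot aU_x$, where $F=\chi_0'h$. By
\eqref{eq:gronwall} on $[0,2]$,
$\|F\|_6+[F]_6\le Ce^{-\beta t}|h(0)|_{6,x}$. Applying $\ell$ to the equation
gives $|\dot a|\le C(|g|_{0,0}+|F|_{0,0})$. Put $Y=\cT_0(g)+I_0$. Then
\eqref{eq:damping} and \eqref{eq:scalar} yield
\begin{equation}\label{eq:Y}
 \cT_6(g)+\int_0^T[\dot a]\dd t\le CY .
\end{equation}

The functions $g_\pm=\chi_\pm g$ solve $\cL^\pm g_\pm=\varphi_\pm+F_\pm$, where
\[
 \varphi_\pm=\cK^\pm g-\dot a\chi_\pm U^S_x,\qquad
 F_\pm=\chi_\pm(F-\dot aZ_x).
\]
By \eqref{eq:K}, \eqref{eq:Ux} and \eqref{eq:Y},
\begin{equation}\label{eq:sources}
 \cX_4^+(\varphi_\pm)\le CY,\qquad \cX_2(F_\pm)\le CI_0+C\eta Y .
\end{equation}
Let $g_\pm^0=(\cL_0^\pm)^{-1}\varphi_\pm$ and $r_\pm=g_\pm-g_\pm^0$.
Lemma~\ref{lem:compare} and \eqref{eq:outer} give
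\begin{equation}\label{eq:r}
 \cT_2(r_\pm)\le CI_0+C\sqrt\eta\,Y .
\end{equation}

Take smooth cutoffs $\tilde\chi_\pm$ equal to $1$ on $\pm x\ge-1$ and to $0$ on
$\pm x\le-2$. Define
\[
 g^0=\sum_\pm\tilde\chi_\pm g^0_\pm,\qquad
 \widetilde\cK^\pm=\cL\tilde\chi_\pm-\tilde\chi_\pm\cL^\pm,\qquad
 \widetilde\cK_0^\pm=\cL^S\tilde\chi_\pm-\tilde\chi_\pm\cL_0^\pm .
\]
As for $\cK^\pm$, these are second-order operators in $x$ with coefficients
$O(e^{-a_0|x|})$. They coincide when $Z=0$ and $s=\sigma$, so the coefficients
of their difference are $O(\eta e^{-a_0|x|})$. Apply $\cL$ to
$g=\sum\tilde\chi_\pm g_\pm$ and compare with $\cL g=F-\dot aU_x$. We find
\[
 \sum_\pm\big(\tilde\chi_\pm\varphi_\pm+\widetilde\cK^\pm g_\pm\big)=-\dot aU^S_x .
\]
It follows that
\[
 \cL^S\big(g^0+aU^S_x\big)
 =\sum_\pm\Big((\widetilde\cK_0^\pm-\widetilde\cK^\pm)g_\pm
       -\widetilde\cK_0^\pm r_\pm\Big).
\]
By \eqref{eq:Y}, \eqref{eq:r} and the argument for \eqref{eq:K}, the $\cX_0^+$
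norm of the right side is at most $CI_0+C\sqrt\eta\,Y$. Lemma~\ref{lem:shock}
gives the same bound for $\cT_0(\mathsf Pg^0)$. Finally,
\[
 g=\mathsf Pg=\mathsf Pg^0+\mathsf P\sum_\pm\tilde\chi_\pm r_\pm .
\]
Hence $Y\le CI_0+C\sqrt\eta\,Y$, and so $Y\le CI_0$ for small $\eta$.

The second and fourth terms of \eqref{eq:linear} are now bounded by
\eqref{eq:Y} and \eqref{eq:sources}. Apply \eqref{eq:outer} to $g_\pm$ to get
$\sup_t\int\|g\|\dd x+\sup_x\int\|g\|\dd t\le CI_0$. With \eqref{eq:damping}, this
bounds the third term. Since $|a|\le CI_0$, \eqref{eq:Ux} and
\eqref{eq:gronwall} give $\int\|h\|\dd x\le CI_0$. Integrating
\eqref{eq:damping} for $h$ in $x$ bounds the first term.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\subsection{Global existence and stability}

Assume \eqref{eq:boot}. By \eqref{eq:Zt}, the function $h=Z_t-\dot XU_x$
satisfies $\cL h=0$. Its initial value is
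$-(f(U_0)-\sigma U_0-B(U_0)U_{0,x})_x$. This vanishes for $U_0=U^S$, so
$I_0\le C\delta$. In Proposition~\ref{prop:linear} we have $g=\chi_0Z_t$ and
$a=-\chi_0\dot X$. We also have $\dot X=-\ell(h)/\ell(U_x)$ and
$|\ddot X|\le C|Z_t|_{0,0}$, which cover the interval $[0,2]$. Therefore
\begin{equation}\label{eq:time}
 \sup_t\big(|\dot X|+\|Z_t\|_{\cA^6}\big)+\int_0^T|\ddot X|\dd t
 +\cT_6(Z_t)+\sup_x\int_0^T|Z_t|_{6,x}\dd t\le C\delta .
\end{equation}

It remains to estimate $\cN(Z)$. Integration of $Z_t$ in time shows that $Z$
is bounded by $C\delta$ in $H^6_{\rm ul}$. The last two equations of the system
then bound $\hat Z_{xx}$ by $C\delta$ in $H^5_{\rm ul}$. The mass equation reads
$sZ_{1,x}=Z_{1,t}-Z_{2,x}-\dot Xv^S_x$ with $s\ge\frac\sigma2$, and it bounds
$Z_{1,x}$ in $H^6_{\rm ul}$. Using the last two equations again, we obtain
\begin{equation}\label{eq:ul}
 \|(Z,Z_x,\hat Z_{xx})\|_{H^6_{\rm ul}}\le C\delta .
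\end{equation}

Consider the equation $A_0w-B_0w_x=F$ at either end state. Its first row is
$-\sigma w_1-w_2=F_1$. Eliminating $w_1$ leaves a constant-coefficient
$2\times2$ differential system for $\hat w$. This system has no eigenvalue
$\mathrm i\xi$ with $\xi\in\R$. Indeed, suppose $(A_0-\mathrm i\xi B_0)z=0$.
Pairing with $z$ and taking imaginary parts gives $\xi B_0z=0$. Hence $A_0z=0$
and $z=0$. Thus a bounded solution $\hat w$ is the convolution of $F$ with an
exponentially decaying kernel, and
\[
 \|w\|_{\cA^6}+\|\hat w_x\|_{\cA^6}\le C\|F\|_{\cA^6}.
\]
Take $w=\chi_\pm Z_x$ and use $\cF U_x=-Z_t$. Then $F$ is the sum of
$-\chi_\pm Z_t$ and of terms of two kinds. Those of the first kind contain a
factor $\chi_\pm'$, $\chi_\pm(U^S-U_\pm)$, or a derivative of $U^S$, and they
vanish when $Z=0$ and $\dot X=0$. They are $O(\delta)$ in $\cA^6$ by
\eqref{eq:time} and \eqref{eq:ul}. The others contain a product of
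$(Z_x,\hat Z_{xx})$ with $(Z,Z_x,\dot X)$, and are $O(\eta\,\cN(Z))$. We conclude
that $\cN(Z)\le C\delta$.

So the left side of \eqref{eq:boot} is at most $C\delta$. It is continuous in
$T$, and it is at most $C\delta$ at $T=0$. Fix $\eta$, and choose $\delta_0$ with
$C\delta_0\le\frac\eta2$. By continuation, the solution is global,
\eqref{eq:boot} holds for all $T$, and \eqref{eq:main} follows.

To prove \eqref{eq:lip}, assume that its right side is finite. Let
$U^\vartheta$ be the solution with datum
$(1-\vartheta)U_0+\vartheta\widetilde U_0$, $0\le\vartheta\le1$. Its derivative in
$\vartheta$, taken in the original frame, solves the linearized equations with
datum $\widetilde U_0-U_0$. The $\cA^6$ norm is translation invariant. We apply
Proposition~\ref{prop:linear} in the shifted frame of $U^\vartheta$ and integrate
in $\vartheta$, as in~\cite{BB}.

\subsection{Large-time behavior}

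Call a datum $W$ \emph{$\nu$-admissible}, with center $y$ and size $\delta$, if
$W(y+\nu\,\cdot)$ satisfies the hypotheses of Theorem~\ref{thm:main} with this
$\delta$. Let $\cS^\nu_tW$ be the corresponding solution of \eqref{eq:nsf}. By
scaling, it is $\nu$-admissible of size at most $C\delta$. Its total variation
and the $L^1$ norm of its time derivative are at most $C$.

Let $\nu_n\to0$, and take admissible data with convergent centers. By Helly's
theorem, a subsequence of the solutions converges in $C([0,T];L^1_{\rm loc})$ for
all $T$. We call the limit a \emph{limit solution}. It is an entropy solution,
because $\nu U_x\to0$ in $L^1$ and
$(R\log v+c_v\log\theta)_t\ge\nu(\frac{\kappa\theta_x}{v\theta})_x$. We use two
uniqueness theorems for the Euler system.
\begin{enumerate}
\item[(U1)] A $BV_{\rm loc}$ entropy solution with Riemann data and values in a
compact positive set equals the classical Riemann solution, provided the latter
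has no vacuum~\cite{CFL}.
\item[(U2)] Entropy solutions $U$ with $U-U_*\in C([0,T];L^1)$ and uniformly
small total variation are determined by their data~\cite[Theorem~1.1]{BG}.
\end{enumerate}

In the original frame, $U(\frac t\nu,\frac x\nu)$ solves \eqref{eq:nsf}, and its
data converge to the Riemann data $U_0(\pm\infty)$. By (U1) it converges to
$U^r(\frac xt)$. This proves that $U(t,t\,\cdot)\to U^r$.

Return to the shifted frame. By \eqref{eq:time}, $s(t)$ has a limit $s_\infty$,
and $U(t)$ converges in $H^6_{\rm loc}$ to a function $U^S_\infty$ of bounded
variation. Since $Z_t\to0$ in $L^2_{\rm loc}$ along a sequence of times,
$U^S_\infty$ is a traveling wave of speed $s_\infty$.

Let $N_i$ be one of the functions in \eqref{eq:transport} for
$\chi_\pm\chi_0Z_t$. By \eqref{eq:linear} and causality, the right side of
\eqref{eq:transport} is integrable on $[0,\infty)\times\R$. Choose $c_1$ so that
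all the speeds satisfy $|\Lambda_i|\ge2c_1$. Suppose $\lambda_i>0$ and
$|\xi|\le c_1t$. Integrate \eqref{eq:transport} over the region
$\{(\tau,y):y<\min(\xi,2c_1\tau-c_1t)\}$. The flux through its boundary is
outward, so $\int_t^\infty N_i(\tau,\xi)\dd\tau$ is bounded by a constant times the
integral of the source over $\{y<2c_1\tau-c_1t\}$. This tends to zero as
$t\to\infty$. The case $\lambda_i<0$ is symmetric. By \eqref{eq:damping} and
\eqref{eq:Zt}, $|Z_t|\le C(\|\chi_0Z_t\|+[\dot s]+e^{-\beta t})$. Hence
\[
 \sup_{|\xi|\le c_1t}|U(t,\xi)-U^S_\infty(\xi)|
 \le\sup_{|\xi|\le c_1t}\int_t^\infty|Z_t(\tau,\xi)|\dd\tau\longrightarrow0 .
\]
It follows that $U^r$ jumps from $U^S_\infty(-\infty)$ to $U^S_\infty(+\infty)$ at
the speed $s_\infty>0$. This jump is its $3$-shock, and Theorem~\ref{thm:main} is
proved.

\subsection{The inviscid limit}

The datum \eqref{eq:prepared} is $\nu$-admissible of size at most $C\delta_1$.
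Since $\|\rho*h\|_{\cA^6}\le C\|h\|_{L^1}$, Theorem~\ref{thm:main} gives
\eqref{eq:uniform}. In what follows, sizes are multiplied by a constant only a
fixed number of times. They remain small if $\delta_1$ is small.

For $\nu$-admissible data $W,\widetilde W$ we have
\begin{equation}\label{eq:nulip}
 \|\cS^\nu_tW-\cS^\nu_t\widetilde W\|_{L^1}
 \le C\big(\|W-\widetilde W\|_{L^1}+\nu\big).
\end{equation}
Indeed, the sizes are small compared with $|U_+-U_-|$, so the centers differ by
at most $C(\|W-\widetilde W\|_{L^1}+\nu)$. By the $BV$ bound, we may translate one
datum so that the centers agree. Then apply \eqref{eq:lip}, together with
$\|h\|_{\cA^6}\le C(\|h\|_{L^1}+\|h_x\|_{\cA^5})$ in the rescaled variables. By
\eqref{eq:speed}, differences propagate in the limit at a speed at most $C_*$. The
error outside the corresponding cone is exponentially small in the distance
divided by $\nu$.

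We claim that if two limit solutions $U,\widetilde U$ have the same datum, with
center $y$, then
\begin{equation}\label{eq:tangent}
 \|U(\tau)-\widetilde U(\tau)\|_{L^1}=o(\tau)\qquad\text{as }\tau\to0,
\end{equation}
uniformly over all such pairs with this datum. First, they coincide on
$|x-y|>C_*\tau$. To see this on the right, take a cutoff
$\chi\in C_c^\infty((y,\infty))$ with $\TV(\chi)\le2$, equal to one on a given
interval. As in~\cite[Lemma~4.2]{Chen}, we move the shock far away. Replace the
approximating data $W$ by
\[
 \chi W+(1-\chi)\,U^S\big(\tfrac{\cdot+L}{\nu}\big),
\]
with $L$ large. These data are admissible for small $\nu$. On a fixed time
interval, a resulting limit solution equals $U_+$ near $x=-\frac L2$ and for large
$x$. Replace it by $U_+$ on $x<-\frac L2$. Then (U2) shows that it is determined by
its datum. By finite speed, $U=\widetilde U$ on the domain of determinacy of the
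interval. The left side is treated in the same way.

If \eqref{eq:tangent} failed along sequences $\tau_n\to0$ and
$U_n,\widetilde U_n$, consider $U_n(\tau_nt,y+\tau_nx)$ and
$\widetilde U_n(\tau_nt,y+\tau_nx)$. Subsequences converge to entropy solutions
with the same Riemann data. They would differ on $|x|\le C_*$ at $t=1$, contrary
to (U1). This proves the claim.

We finish with the error argument of~\cite{B95}. By finite speed, we may assume
that $Z_0$ has compact support. Let $U$ be one limit solution obtained from
\eqref{eq:prepared}. For each $t$, the function $U(t+\cdot)$ is a limit solution,
with some center $y(t)$. The function $U(t)-U^E(\cdot-y(t))$ has compact support
and total variation at most $C\delta_1$. Let $W^\nu_t$ be the datum built from
$U(t)$ as in \eqref{eq:prepared}, with center $y(t)$. Then
$\|W^\nu_t-U(t)\|_{L^1}\le C\nu$. Fix $T$ and put
\[
 \Psi(t)=\limsup_{\nu\to0}\|\cS^\nu_{T-t}W^\nu_t-U(T)\|_{L^1}.
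\]
By \eqref{eq:nulip},
\[
 |\Psi(t+\tau)-\Psi(t)|
 \le C\limsup_{\nu\to0}\|\cS^\nu_\tau W^\nu_t-U(t+\tau)\|_{L^1}\le C\tau .
\]
By \eqref{eq:speed}, large $|x|$ do not contribute to the upper limit. It
therefore equals $\|\widetilde U(\tau)-U(t+\tau)\|_{L^1}$ for some limit solution
$\widetilde U$ with datum $U(t)$, and this is $o(\tau)$ by \eqref{eq:tangent}. So
$\Psi$ is Lipschitz with zero right derivative, and $\Psi(0)=\Psi(T)=0$. The whole
family $U^\nu(T)$ thus converges to $U(T)$. The uniform Lipschitz bound in time
makes the convergence locally uniform in $T$. This proves
Theorem~\ref{thm:limit}.

\subsection{Data of large total variation}

The reflection $(x,u)\mapsto(-x,-u)$ extends the preceding results to $1$-shocks.
Every positive state is the left state of a weak, hence stable, shock, and also
the right state of one. By compactness, we can select finitely many weak shocks
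and a number $\delta_\Omega$ with the following property. Each state of $\Omega$
is close to the left state of one of them and to the right state of another. Both
this distance and $\delta_\Omega$ are much smaller than the threshold $\delta_1$ of
the shock in question.

Cover $\R$ by finitely many open intervals $I_k$, two of them unbounded. We
require that a slightly larger interval $\widetilde I_k$ contains at most one
$x_j$, and that the variation of $U_0$ on $\widetilde I_k$ is small in the following
sense. If $x_j\in\widetilde I_k$, the variation apart from that jump is much smaller
than the threshold of $U^S_j$, and we assign to $I_k$ this profile, centered at
$x_j$. Otherwise the variation is at most $2\delta_\Omega$, and we assign one of the
weak profiles, centered at a positive distance from $\widetilde I_k$. Such a cover
exists because $U_0$ has finite variation.

Multiply the difference between $U^\nu(0)$ and the assigned rescaled profile by a
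cutoff that equals one on $I_k$ and is supported in $\widetilde I_k$. For small
$\nu$, this produces a $\nu$-admissible datum $W^\nu_k$ that agrees with $U^\nu(0)$
on $I_k$. It differs by $o(1)$ in $L^1$ from a translate of a datum of the form
\eqref{eq:prepared}. By Theorem~\ref{thm:limit} and \eqref{eq:nulip}, the solutions
$\cS^\nu_tW^\nu_k$ have uniformly bounded variation and converge as $\nu\to0$.

There is $d_0>0$ such that each interval $[x-d_0,x+d_0]$ lies in some $I_k$. Suppose
that, on some time interval, the rescaled solution $U^\nu$ stays in a fixed compact
positive set and is bounded in $H^6_{\rm ul}$. By \eqref{eq:speed}, its rescaled
local $H^6$ distance from $\cS^\nu_tW^\nu_k$ at the point $x$ is then at most
\[
 C\exp\Big(\frac{Ct-\alpha\operatorname{dist}(x,\R\setminus I_k)}{\nu}\Big).
\]
For $t\le T=\frac{\alpha d_0}{2C}$, this is exponentially small where the distance is
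at least $d_0$. Its sum over the cells of length $\nu$ in that set tends to zero with
$\nu$. The assumed bounds therefore persist, the rescaled $U^\nu_x$ stays bounded in
$H^2$, and $U^\nu$ exists on $[0,T]$. It inherits the $BV$ bound and the convergence
from the finitely many functions $\cS^\nu_tW^\nu_k$. This completes the proof of
Theorem~\ref{thm:large}.

\begin{thebibliography}{99}
\bibitem{BB}
S.~Bianchini and A.~Bressan,
Vanishing viscosity solutions of nonlinear hyperbolic systems,
\emph{Ann. of Math.} \textbf{161} (2005), 223--342.

\bibitem{B95}
A.~Bressan,
The unique limit of the Glimm scheme,
\emph{Arch. Ration. Mech. Anal.} \textbf{130} (1995), 205--230.

\bibitem{Bsurvey}
A.~Bressan,
One dimensional hyperbolic conservation laws: past and future,
arXiv:2310.16707 (2023).

\bibitem{BG}
A.~Bressan and G.~Guerra,
Unique solutions to hyperbolic conservation laws with a strictly convex entropy,
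\emph{J. Differential Equations} \textbf{387} (2024), 432--447.

\bibitem{CKV}
G.~Chen, M.-J.~Kang, and A.~F.~Vasseur,
From Navier--Stokes to BV solutions of the barotropic Euler equations,
arXiv:2401.09305 (2024).

\bibitem{CFL}
G.-Q.~Chen, H.~Frid, and Y.~Li,
Uniqueness and stability of Riemann solutions with large oscillation in gas dynamics,
\emph{Comm. Math. Phys.} \textbf{228} (2002), 201--217.

\bibitem{Chen}
L.~Chen,
Time-decay rates toward a rarefaction--contact--shock composite wave for the
one-dimensional Navier--Stokes--Fourier equations,
arXiv:2611.23912 (2026).

\bibitem{CW}
L.~Chen and Y.~Wang,
Time-decay rates toward viscous shock waves for the one-dimensional compressible
Navier--Stokes--Fourier system,
arXiv:2611.22836 (2026).

\bibitem{Chern}
I-L.~Chern,
Stability theorem and truncation error analysis for the Glimm scheme and for a
front tracking method for flows with strong discontinuities,
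\emph{Comm. Pure Appl. Math.} \textbf{42} (1989), 815--844.

\bibitem{FLV}
C.~Faile, I.~Lacroix-Violet, and A.~F.~Vasseur,
Uniqueness and stability of entropy waves among vanishing dissipation limits from
the Navier--Stokes--Fourier system,
arXiv:2610.14383 (2026).

\bibitem{Gil}
D.~Gilbarg,
The existence and limit behavior of the one-dimensional shock layer,
\emph{Amer. J. Math.} \textbf{73} (1951), 256--274.

\bibitem{Glimm}
J.~Glimm,
Solutions in the large for nonlinear hyperbolic systems of equations,
\emph{Comm. Pure Appl. Math.} \textbf{18} (1965), 697--715.

\bibitem{GX}
J.~Goodman and Z.~Xin,
Viscous limits for piecewise smooth solutions to systems of conservation laws,
\emph{Arch. Ration. Mech. Anal.} \textbf{121} (1992), 235--265.

\bibitem{GMWZ}
O.~Gu\`es, G.~M\'etivier, M.~Williams, and K.~Zumbrun,
Navier--Stokes regularization of multidimensional Euler shocks,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{39} (2006), 75--175.

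\bibitem{HJ}
B.~Haspot and A.~Jana,
Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in
1-d with nonlinear viscosity: Part-I, Uniform BV estimates,
arXiv:2512.15620 (2025).

\bibitem{HLZ}
J.~Humpherys, G.~Lyng, and K.~Zumbrun,
Spectral stability of ideal-gas shock layers,
\emph{Arch. Ration. Mech. Anal.} \textbf{194} (2009), 1029--1079.

\bibitem{HZ}
J.~Humpherys and K.~Zumbrun,
Spectral stability of small-amplitude shock profiles for dissipative symmetric
hyperbolic-parabolic systems,
\emph{Z. Angew. Math. Phys.} \textbf{53} (2002), 20--34.

\bibitem{Kanel}
Ya.~I.~Kanel',
On a model system of equations of one-dimensional gas motion,
\emph{Differ. Uravn.} \textbf{4} (1968), 721--734.

\bibitem{KVW}
M.-J.~Kang, A.~F.~Vasseur, and Y.~Wang,
Time-asymptotic stability of generic Riemann solutions for compressible
Navier--Stokes--Fourier equations,
\emph{Arch. Ration. Mech. Anal.} \textbf{249} (2025), Paper No.~42.

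\bibitem{LT}
M.~Lewicka and K.~Trivisa,
On the $L^1$ well posedness of systems of conservation laws near solutions
containing two large shocks,
\emph{J. Differential Equations} \textbf{179} (2002), 133--177.

\bibitem{MZ03}
C.~Mascia and K.~Zumbrun,
Pointwise Green function bounds for shock profiles of systems with real viscosity,
\emph{Arch. Ration. Mech. Anal.} \textbf{169} (2003), 177--263.

\bibitem{MZ04}
C.~Mascia and K.~Zumbrun,
Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems,
\emph{Arch. Ration. Mech. Anal.} \textbf{172} (2004), 93--131.

\bibitem{MZweak}
C.~Mascia and K.~Zumbrun,
Stability of small-amplitude shock profiles of symmetric hyperbolic-parabolic systems,
\emph{Comm. Pure Appl. Math.} \textbf{57} (2004), 841--876.

\bibitem{Rou}
F.~Rousset,
Viscous approximation of strong shocks of systems of conservation laws,
\emph{SIAM J. Math. Anal.} \textbf{35} (2003), 492--519.

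\bibitem{Sch}
S.~Schochet,
Sufficient conditions for local existence via Glimm's scheme for large BV data,
\emph{J. Differential Equations} \textbf{89} (1991), 317--354.

\bibitem{WYZ}
H.~Wang, S.-H.~Yu, and X.~Zhang,
Global well-posedness of compressible Navier--Stokes equation with $BV\cap L^1$
initial data,
\emph{Arch. Ration. Mech. Anal.} \textbf{245} (2022), 375--477.
\end{thebibliography}
\end{document}
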